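\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Conf}{Conf}
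\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Single-valued solutions of the KZB equations\\ for $SL(n,\bC)$ at complex level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the Knizhnik--Zamolodchikov--Bernard equations which are single-valued both on the moduli space of stable bundles and on the moduli space of curves, as the partition function of the $SL(n,\bC)/SU(n)$ WZNW model is expected to be. For bundles of degree prime to $n$ in genus $g\geq n^2-1$, square-integrable solutions exist at every non-critical complex level $k$ with $\re(k+n)\leq0$. In the open half-plane they are unique up to a factor, except possibly at a discrete set of levels, and at large level they are Borel sums. On the boundary line we obtain the mapping class group invariant state of complex Chern--Simons theory predicted by the quantum analytic Langlands correspondence.
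\end{abstract}
\tableofcontents

\section{Introduction}

The quantised Hitchin system has a deformation in which the eigenvalue equations become the Knizhnik--Zamolodchikov--Bernard (KZB) equations. One of the aims that Dinh and Teschner set for their Separation of Variables is to produce single-valued solutions of these equations from Liouville theory \cite[Section 1.5]{DT}. In this paper we obtain such solutions directly from the geometry of Higgs fields. The method works in higher rank and at complex level, and it also proves uniqueness.

\subsection{From Hitchin's Hamiltonians to the KZB equations}

Fix $n\geq2$, a degree prime to $n$, and a closed oriented surface $\Sigma$ of genus
\[ g\geq n^2-1 . \]
For $n=2$ this allows every $g\geq3$. Let $\T$ be Teichm\"uller space. The moduli spaces of stable bundles on $X_\tau$, $\tau\in\T$, of rank $n$ and fixed determinant of the given degree are all identified, by the Narasimhan--Seshadri theorem, with one compact real analytic symplectic manifold $(\N,\omega)$. We normalise its Liouville measure to have mass one. Let $\Gamma$ be the extension of the mapping class group by $H^1(\Sigma,\mathbb Z/n)$ which acts on $\T\times\N$, the finite subgroup acting by tensor product. A $\Gamma$-invariant function on $\T\times\N$ is a single-valued function of a curve and a $PGL_n$-bundle.

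In a unitary frame the KZB equations of level $k$ and their anti-holomorphic counterparts combine into
\begin{equation}\label{KZB}
\ka\, d\psi=\Phi\psi,\qquad \ka=-(k+n).
\end{equation}
Here $\psi$ is a function on $\T\times\N$, $d$ is the differential along $\T$, and $\Phi$ is a one-form on $\T$ whose components are second-order operators on $\N$ (Proposition \ref{unmarked}). These components are the real and imaginary parts of the quantised quadratic Hitchin Hamiltonians. For $n=2$ one has $\ka=b^{-2}$ in the notation of Liouville theory. For imaginary $\ka$, equation \eqref{KZB} says that $\psi$ is parallel for the Hitchin--Witten connection \cite{Wi,AG} with vanishing integer level.

\subsection{Single-valued solutions}

Let $\Sol(\ka)$ be the space of $\Gamma$-invariant functions $\psi\in L^2_{\rm loc}(\T;H^1(\N))$ which satisfy \eqref{KZB} as distributions. Here $H^1(\N)$ is the Sobolev space. Fix a small ball $O\subset\T$ with centre $\tau_0$, and let $\ell(\psi)$ be the mean of $\psi$ over $O\times\N$.

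\begin{theorem}\label{main}
\begin{enumerate}[label=(\roman*)]
\item $\Sol(\ka)\neq0$ for every $\ka\neq0$ with $\re\ka\geq0$. For imaginary $\ka$ there is a solution with $\|\psi(\tau)\|_{L^2(\N)}=1$ for almost all $\tau$.
\item For $\re\ka>0$ the space $\Sol(\ka)$ is finite-dimensional. It has dimension one outside a bounded discrete subset of this half-plane.
\item There is a unique invariant formal solution $z=\sum_{m\geq0}z_m\ka^{-m}$ with smooth coefficients and $\ell(z)=1$. For $\re\ka>0$ and $|\ka|$ large there is a unique $Z_\ka\in\Sol(\ka)$ with $\ell(Z_\ka)=1$, and it is holomorphic in $\ka$. For each compact $K\subset\T$ there are $C$ and $\ka_K$ such that
\[
\Big\|Z_\ka-\sum_{j<m}z_j\ka^{-j}\Big\|_{H^1(K\times\N)}\leq C^{m+1}m!\,|\ka|^{-m}
\qquad(m\geq0,\ \re\ka\geq\ka_K).
\]
\end{enumerate}
\end{theorem}

By the Nevanlinna--Sokal theorem \cite{So}, the last estimate identifies $Z_\ka$ with the Borel sum of $z$.

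The main analytic difficulty comes from the wobbly bundles, those which carry a non-zero nilpotent Higgs field. The Hitchin Hamiltonians fail to be jointly elliptic there. Our starting point is that the \emph{divergence} of $\Phi$ along $\T$ is elliptic everywhere and bounded below. On a complete curve in the moduli space of curves, integration by parts turns this into a coercive estimate for \eqref{KZB}. Section 2 sets up this geometry. In Section 3 we construct the formal solution and bound its coefficients. In Section 4 we sum it and continue the sum in $\ka$.

\subsection{Relation to the quantum analytic Langlands correspondence}

Gaiotto and Teschner \cite{GT} propose to deform the analytic Langlands correspondence \cite{EFK} by passing to imaginary $\ka$. Their picture rests on a spherical vector, a normalisable KZB solution which is single-valued over the moduli space of curves. They represent it by the partition function of the $H_3^+$ model, continued to these levels. Theorem \ref{main}(i) proves that a solution with these properties exists on the components considered here.

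The relation between the $H_3^+$ model and Liouville theory was found in \cite{RT,HS}. The closest rigorous result is due to Guillarmou, Kupiainen and Rhodes \cite{GKR}. They construct the path integral and prove this relation for $n=2$, trivial determinant and real $\ka>1$. Formal expansions of the Hitchin--Witten connection were studied by Andersen and Malus\`a \cite{AM}, who use in genus one that the connection form is the differential of the Laplacian. We know of no earlier construction in higher genus at non-real level or for $n>2$.

Two geometric ideas are borrowed. The plurisubharmonicity of the Hodge norm goes back to Griffiths. It was brought into dynamics by Forni \cite{Fo}, and its use for mapping class group actions is described in \cite{Fi}. The non-degeneracy argument in Lemma \ref{convex} follows the Clifford-type method of Landesman and Litt \cite{LL}.

\subsection{Scope and further generalisations}

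We do not prove the further conjecture of \cite{GT} that Verlinde line operators generate the whole Hilbert space from the spherical vector. Nor do we compare $Z_\ka$ with a path integral, or prove uniqueness at imaginary $\ka$. Coprimality is used to make $\N$ smooth and compact. The genus bound enters through Lemma \ref{convex} and through the existence of complete curves, which needs $g\geq3$. We do show that $Z_\ka$ plays the role assigned to the partition function in Gaw\k{e}dzki's formula \cite{Ga} for the scalar product of conformal blocks (Corollary \ref{blocks}).

\section{Moduli spaces and KZB connections}

\subsection{Moduli spaces of stable bundles}

For $E\in\N$ we regard $\End E=\bC\oplus\ad E$ as a unitary local system on $\Sigma$. Then $H^0(\Sigma,\ad E)=0$ and $T_E\N\otimes\bC=H^1(\Sigma,\ad E)$. For given $\tau$, the covectors of type $(1,0)$ are the Higgs fields $\phi\in H^0(X_\tau,\ad E\otimes K)$. We write $|\cdot|_\tau$ for the K\"ahler norm.

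We use three standard facts. The manifold $\N$ is connected and simply connected \cite{AB}. The action of $\Gamma$ on $\N$ is ergodic \cite{Go,PX}. Finally, $\ad E$ is irreducible for a dense set of $E$: reducibility is a real analytic condition, and it fails when the holonomy is dense.

\begin{lemma}\label{convex}
For a non-zero real covector $\xi\in T^*_E\N$, the function $\tau\mapsto|\xi|^2_\tau$ is plurisubharmonic, and its Levi form is non-zero at every point of $\T$.
\end{lemma}

\begin{proof}
Let $\phi$ be the $(1,0)$-part of $\xi$ at a point $X$ of $\T$. The Hodge structures on $H^1(\Sigma,\ad E)$ define a holomorphic map $Z$ from $\T$ to the Siegel disc, which we normalise to vanish at $X$. Its derivative along $v\in H^1(X,T_X)$ is the cup product with $v$. Up to a positive factor,
\[ |\xi|^2=|\phi|^2+2\re Z(\phi,\phi)+2|Z\phi|^2+O(|Z|^3). \]
So the Levi form is a positive multiple of $\|v\cup\phi\|^2$, where $v\cup\phi\in H^1(X,\ad E)$.

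Suppose that this vanishes for all $v$. Let $L\subset\ad E$ be the saturation of the image of $\phi:T_X\to\ad E$, and put $\mathcal Q=\ad E/L$. Since $\ad E$ is semistable of degree zero, $\deg L=-e\leq0$. The map $H^1(T_X)\to H^1(L)$ is onto, so $H^1(L)\to H^1(\ad E)$ is zero. Hence
\[ h^0(\mathcal Q)=h^1(L)=g-1+e. \]
The global sections generate a subsheaf $\mathcal Q'\subset\mathcal Q$ of rank $r\leq n^2-2$ and, by semistability, of degree $e'\leq e$. A general choice of $r-1$ sections gives an exact sequence $0\to\mathcal O^{r-1}\to\mathcal Q'\to\det\mathcal Q'\to0$.

If $e'>0$ then $h^0(\det\mathcal Q')\leq e'$, so $g\leq r$, contrary to the genus bound. If $e'=0$ then $\mathcal Q'$ is trivial and $g-1+e=r$. This forces $e=0$, $r=n^2-2$ and $\mathcal Q'=\mathcal Q$. But the self-dual bundle $\ad E$ has no sections, so it has no trivial quotient.
\end{proof}

\subsection{Complete curves in the moduli space of curves}

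Let $M$ be the moduli space of curves with a level three structure. It is a manifold of dimension $\nu=3g-3$ covered by $\T$, and $\Gamma$-invariant functions and forms on $\T$ descend to it. Let $\eta$ be its Weil--Petersson form. As $g\geq3$, the Satake compactification of $M$ is projective with boundary of codimension at least two. By Bertini's theorem, any two points of $M$ lie on a smooth connected complete curve in $M$.

\begin{lemma}\label{expand}
Every non-zero covector of $\N$ has an unbounded $\Gamma$-orbit. Hence for every $L>0$ there is a finite set $S\subset\Gamma$ with $\max_{\gamma\in S}|\gamma\xi|_{\tau_0}\geq L|\xi|_{\tau_0}$ for all $\xi\in T^*\N$.
\end{lemma}

\begin{proof}
Suppose the orbit of $\xi\neq0$ has compact closure $Y$. Then $\max_{\xi'\in Y}|\xi'|^2_\tau$ is a positive continuous plurisubharmonic function on $M$. It is constant on complete curves, hence constant. If $\xi'$ attains the maximum at $\tau_0$, then $|\xi'|^2_\tau$ has a maximum at $\tau_0$. This contradicts Lemma \ref{convex}. The second claim follows from compactness of the unit cosphere bundle.
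\end{proof}

\paragraph{Averages over families of curves.}
Given a point of $M$, choose sections $f'=(f_0,f_1)$ and $f''=(f_2,\dots,f_\nu)$ of a very ample bundle on the compactification as follows. The equations $f''=0$ cut out transversally a connected curve in $M$ through the point. The map $(f_0:f_1)$ is defined everywhere on this curve and unramified at the point. For $a\in\mathrm{Hom}(\bC^2,\bC^{\nu-1})$ put $B_a=\{f''=af'\}$, and let $|a|$ be the Hilbert--Schmidt norm. For small $R$, the curves $B_a$ with $|a|\leq R$ form a smooth family of complete curves in $M$. For a two-form $\beta$ on $M$ we set
\[ \Av(\beta)=\int_{|a|<R}da\int_{B_a}\beta . \]
The curves with $|a|<R$ sweep out the connected open set $\{|f''|<R|f'|\}$. Let $U$ be the part of this set where $(f_0:\dots:f_\nu)$ is a local isomorphism. It is connected and contains the given point.

An \emph{average} will mean a finite sum of such functionals. Its \emph{domain} $U$ is the union of the corresponding sets.

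\begin{lemma}\label{average}
Let $\Av$ be an average with domain $U$.
\begin{enumerate}[label=(\roman*)]
\item For a semipositive $(1,1)$-form $\beta$ we have $c_K\int_K\tr\beta\leq\Av(\beta)\leq C\int_{\overline U}\tr\beta$. Here $K\subset U$ is any compact set and $c_K>0$.
\item For each $\epsilon>0$ there are a compact $K\subset U$ and a constant $C$ such that, for all real locally Lipschitz functions $u$,
\[ \Av(u^2\eta)\leq\epsilon\Av(du\wedge d^cu)+C\int_Ku^2 . \]
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one family. The incidence manifold $\{(a,p):p\in B_a,\ |a|<R\}$ maps submersively to $M$, and its fibre over $p$ is a ball in the affine space $\{a:af'(p)=f''(p)\}$. For $p\in U$, the tangent directions of the corresponding curves fill an open set of directions at $p$. Fubini's theorem gives (i).

If $|a|\leq R$, then $|ax|=R|x|$ holds for at most one $x\in\mathbb P^1$. So $B_a\setminus U$ is finite for every $|a|\leq R$. By Dini's theorem we can choose $K$ so that the areas of the sets $B_a\setminus K$ are uniformly small. H\"older's inequality and the Sobolev embedding $H^1\subset L^4$, which is uniform in the family, give
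\[ \int_{B_a\setminus K}u^2\eta\leq\delta\int_{B_a}(u^2\eta+du\wedge d^cu) \]
with $\delta$ as small as we like. Integrating over $a$ proves (ii).
\end{proof}

Fix a connected compact set in $\T$ containing $O$ and its translates under a finite generating set of $\Gamma$. We call an average \emph{admissible} if its domain is connected and contains the image of this set. By ergodicity,
\begin{equation}\label{const}
\text{an invariant $\psi$ with $d\psi=0$ over an admissible domain is constant there.}
\end{equation}
By adding more and more families we obtain admissible averages $\Av_1\leq\Av_2\leq\cdots$ whose domains exhaust $M$.

\subsection{The KZB connection in unitary frames}

\paragraph{The chiral operators.}
Let $\CL$ be the determinant line bundle, normalised by $K_\N=\CL^{-2n}$. Only $\CL^n$ is defined globally. Attach representations $V_i$ of $\mathfrak{sl}_n$ to marked points $z_i$, and let $\CV$ be the associated, locally defined, bundle on the moduli space of bundles. A function or form which depends only on the pointed curve is called \emph{scalar}.

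The Sugawara construction lifts a holomorphic vector field $v$ on the moduli space of pointed curves to a holomorphic differential operator $\sH_v$ on $\CV\otimes\CL^k$, well defined up to a scalar. Represent $v$ by a vector field $v(z)$ on the boundary of coordinate discs containing the marked points. In local trivialisations and coordinates $y_l$ on the moduli space of bundles, one has \cite{Fe}
\begin{equation}\label{sug}
\begin{aligned}
\sH_v&=\pa_v+\frac{1}{2(k+n)}\oint v(z)\big(\tr\mathsf J(z)^2+\tr q_1(z)\mathsf J(z)+kq_2(z)\big)\frac{dz}{2\pi i},\\
\mathsf J(z)&=\sum_l\phi_l(z)\pa_{y_l}+kq(z)+\sum_i\mathsf r(z,z_i)^{(i)} .
\end{aligned}
\end{equation}
Here $\phi_l$ is the Higgs field $dy_l$, and $(i)$ denotes the action on $V_i$. The holomorphic data $q,q_1,q_2,\mathsf r$ do not depend on $k$, and the kernel $\mathsf r$ has a simple pole on the diagonal with residue the Casimir tensor $\Omega$.

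We quote the fact that these operators are natural, and that $[\sH_v,\sH_w]-\sH_{[v,w]}$ is scalar, for every complex $k\neq-n$ \cite{TUY,Fe,BZF}. The construction is local on the moduli space of bundles and does not depend on their degree. Formula \eqref{sug} also shows the following.
\begin{enumerate}[label=(K\arabic*)]
\item Points carrying the trivial representation may be forgotten.
\item The operator which moves only $z_i$ is
\[ \pa_{z_i}+\frac{1}{k+n}\Big(\sum_l\phi_l(z_i)^{(i)}\pa_{y_l}+kq(z_i)^{(i)}+b_i\Big), \]
with a matrix function $b_i$ independent of $k$.
\item If $z_1,z_2$ lie in one disc, the only singular term at $z_1=z_2$ is a constant multiple of $(k+n)^{-1}\Omega\,d\log(z_1-z_2)$. On the diagonal, the operators preserving $z_1-z_2$ become the one-point operators for $V_1\otimes V_2$.
\end{enumerate}

Conjugating everything in $\sH_v$ except $k$ gives operators which commute with all $\sH_w$. Together they define a connection with scalar curvature form on smooth sections of $\CV\otimes\overline\CV\otimes|\CL|^{2k}$. We write $|\CL|^{2k}=|\CL|^{-2\ka}\otimes|K_\N|$. The first factor is trivialised by the prequantum metric of $\CL$ and the second by the Liouville half-density. Put $t=1/\ka$.

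\begin{proposition}\label{unmarked}
Without marked points the connection is, up to a scalar form, $d-t\Phi$ with
\[ \Phi=dA+\Theta . \]
Here $A(\tau)$ is a fixed positive multiple of the non-negative Laplacian of $(\N,|\cdot|_\tau)$, and $\Theta$ is a one-form on $\T$ with values in real functions of mean zero on $\N$. The form $\Phi$ is $\Gamma$-invariant and has real analytic coefficients, and $d-t\Phi$ is flat.
\end{proposition}

\begin{proof}
Let $k=nm$ with $m$ a positive integer. Holomorphic differential operators of order at most two on $\CL^k$ are constant \cite{Hi}, so $\sH_v$ agrees with Hitchin's operator up to a scalar. In the notation of \cite{AG}, the latter is
\[ \nabla^T_V+V'[F]+\frac{1}{4m+4}\big(\Delta_{G(V)}+2\nabla_{G(V)\cdot dF}-4V'[F]\big). \]
Here $F$ is the Ricci potential, $\Delta_G=\mathrm{div}(G\nabla\,\cdot\,)$, and $G(V)+\overline G(V)$ is minus the variation of the inverse metric. Only derivatives of type $(1,0)$ occur for $V$ of type $(1,0)$. So on $\CL^k\otimes\overline\CL{}^k$, trivialised by the metric, the same formula holds with ordinary derivatives.

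Passing to the Liouville frame is conjugation by $e^F$. It removes the term $V'[F]$ and turns the bracket into $\Delta_{G(V)}$ plus a function. Adding the conjugate operator gives the stated form, with $A$ equal to $n/4$ times the Laplacian. Both sides are rational in $k$, so the identity holds for all $k\neq-n$. We subtract a scalar form to give $\Theta$ mean zero.

The curvature $-t\,d\Theta+t^2\Phi\wedge\Phi$ is scalar. Its first term has mean zero and its second is a skew-symmetric operator, so both vanish. Analyticity follows from \eqref{sug}, since the Narasimhan--Seshadri identification and both frames are real analytic.
\end{proof}

Other invariant flat normalisations, such as the usual one involving the central charge, differ from ours by a closed invariant one-form. This form is the differential of an invariant function because $H^1(\Gamma,\bC)=0$. The normalisation therefore has no effect on existence or uniqueness.

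\paragraph{Two marked points.}
Now take $V_1=\bC^n$ and $V_2=V_1^*$. Let $\CC\to\T$ be the bundle with fibres $\Conf_2(X_\tau)$, the spaces of ordered pairs of distinct points. The unitary structure identifies $\CV\otimes\overline\CV$ with the bundle $\End E_{z_1}\otimes\End E_{z_2}$ on $\CC\times\N$. This bundle has a flat unitary connection $\nabla_0$ along $\CC$, with parallel section $\one=\mathrm{Id}\otimes\mathrm{Id}$.

\begin{proposition}\label{marked}
Up to a scalar form, the two-point connection is $\nabla=\nabla_0+t\nabla_1$. Here $\nabla_1$ is an invariant one-form on $\CC$ with values in differential operators along $\N$. On a fibre of $\CC\to\T$ these operators have order one, with symbol
\[ J(\xi)(a\otimes b)=\big(\phi(z_1)a+a\phi'(z_1)\big)\otimes b-a\otimes\big(b\phi(z_2)+\phi'(z_2)b\big). \]
The forms $\phi,\phi'$ are fixed non-zero multiples of the holomorphic and anti-holomorphic $\ad E$-valued one-forms which make up the complex covector $\xi$.
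\end{proposition}

\begin{proof}
Compare \eqref{sug} with the unmarked operator. In the integrand, each additional term is either independent of $k$, or is $k$ times a matrix function linear in the generators of $\mathfrak{sl}_n$. This remains true in our frame for $|\CL|^{2k}$. By Proposition \ref{unmarked}, the connection is therefore $\nabla_0+\mu+\bar\mu+t\nabla_1$ up to scalars, where $\mu$ is a $(1,0)$-form on $\CC$ with values in $\ad E_{z_1}\oplus\ad E_{z_2}$. We fix the scalar part by $\langle\nabla_1\one,\one\rangle_{L^2(\N)}=0$. The symbol is read off from (K2). It remains to show that $\mu=0$.

By (K2), the term of order $t^0$ in the direction $z_i$ is the holomorphic connection on $\mathbb P E$ with form $q-\sum_l\phi_l\,\pa_{y_l}\log h$, where $h$ is the metric of $\CL$. As $E$ varies, its $\bar\pa$-derivative is a constant multiple of $\omega$. The same is true of the unitary connection: its variation along a harmonic $(0,1)$-form $\alpha$ is $\alpha-\alpha^\dagger$, with antilinear part $-\alpha^\dagger$. The difference of the two connections is a Higgs field for each $E$, that is, a $(1,0)$-form $\theta$ on $\N$, and $\bar\pa\theta=c\,\omega$. Thus $c=0$, and $\theta=0$ because $\N$ has no holomorphic one-forms.

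So $\mu$ vanishes on the fibres of $\CC\to\T$. Flatness at order $t^0$ now shows that its remaining components are parallel along these fibres. They vanish because $H^0(\Sigma,\ad E)=0$.
\end{proof}

We write $j\xi=\phi+\phi'$. Then $j:T^*_E\N\otimes\bC\to H^1(\Sigma,\ad E)$ is an isomorphism, and
\begin{equation}\label{Jone}
J(\xi)\one=j\xi\otimes\mathrm{Id}-\mathrm{Id}\otimes j\xi .
\end{equation}
As $\omega$ has type $(1,1)$, the tensor $(j\otimes j)\omega$ is a non-zero multiple of the Poincar\'e duality tensor.

\section{Formal solutions}

We first solve the two-point equations in powers of $t$. There the obstructions lie in the cohomology of a configuration space, which can be computed. We then let the two points collide, and finally estimate the coefficients.

\subsection{Solutions with two marked points}

Let $\CF$ be the local system on $\CC$ whose fibre consists of the smooth sections of $\End E_{z_1}\otimes\End E_{z_2}$ over $\N$. It splits orthogonally as $\CF=\bC\one\oplus\CF_0$. Write $C_0^\infty$ for the smooth functions of mean zero on $\N$, and $\mathfrak X$ for the complex vector fields.

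\begin{lemma}\label{cohom}
\begin{enumerate}[label=(\roman*)]
\item We have $H^0(\CC,\CF_0)=C_0^\infty\one$ and
\[ H^1(\CC,\CF_0)=\big(\mathfrak X\oplus (C_0^\infty\otimes H^1(\Sigma,\bC))\big)^{\oplus2}. \]
\item The classes $[J(\beta)\one]$, for $\beta$ a complex one-form on $\N$, form the antidiagonal copy $\mathfrak X^-$ of $\mathfrak X$. Neither $H^1(\CC,\CF_0)$ nor its quotient by $\mathfrak X^-$ has non-zero $\Gamma$-invariants.
\item If $\ad E$ is irreducible, the kernel of $H^1(\Sigma,\ad E)^{\otimes2}\to H^2(\Conf_2\Sigma,\ad E\boxtimes\ad E)$ is spanned by the Poincar\'e duality tensor.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\CC$ retracts onto a fibre. Fix $E$ and take coefficients in $\End E\boxtimes\End E$. The diagonal $\Delta$ gives the Gysin sequence
\[ 0\to H^1(\Sigma^2)\to H^1(\Conf_2\Sigma)\to H^0(\Delta)\to H^2(\Sigma^2)\to H^2(\Conf_2\Sigma). \]
An element of $H^0(\Delta)$ is an endomorphism of the semisimple local system $\End E$. The $H^1\otimes H^1$ component of its image is, up to sign, the induced endomorphism of $H^1(\Sigma,\End E)$. Every non-zero local system on $\Sigma$ has $H^1\neq0$, so this map is injective. Hence $H^1(\Conf_2\Sigma)=H^1(\Sigma,\End E)^{\oplus2}$, while $H^0=\bC$. These dimensions do not depend on $E$. The first two differentials of a finite cochain complex therefore have constant rank over $\N$, and we may pass to smooth sections. This proves (i). The same sequence proves (iii).

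The first claim of (ii) is \eqref{Jone}. An invariant vector field vanishes by Lemma \ref{expand}. An equivariant continuous map $\N\to H^1(\Sigma,\bC)$ has compact $Sp(2g,\mathbb Z)$-invariant image, so it also vanishes.
\end{proof}

\begin{proposition}\label{twopoint}
There is a unique series $\Psi=\one+\sum_{m\geq1}t^m\Psi_m$, with $\Psi_m$ smooth sections of $\CF_0$ over $\CC$, such that $\nabla\Psi=\alpha\Psi$ for a formal scalar one-form $\alpha$. It is $\Gamma$-invariant.
\end{proposition}

\begin{proof}
Call a series of this shape \emph{$m$-parallel} if
\[ \nabla\Psi=\alpha\Psi+t^{m+1}\varpi+O(t^{m+2}), \]
with $\alpha=O(t)$ scalar and $\varpi$ a one-form with values in $\CF_0$. Since $\nabla^2$ is scalar, $\nabla_0\varpi=0$. The class $o(\Psi)=[\varpi]$ vanishes exactly when a change of $\Psi_{m+1}$ makes $\Psi$ $(m+1)$-parallel. Every series is $0$-parallel, and for $m=0$ the class $o(\Psi)$ does not depend on $\Psi$. It is therefore invariant, hence zero. Now let $m\geq1$.

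\medskip\noindent\textbf{Step 1: Dependence on $\Psi$.}
Suppose two $m$-parallel series first differ at order $i\leq m$. The difference at that order is $\nabla_0$-parallel, so
\[ \Psi'=(1+t^if)\Psi+t^{i+1}Y+O(t^{i+2}),\qquad 0\neq f\in C_0^\infty . \]
On a fibre of $\CC\to\T$ this gives
\[ (\nabla-\alpha)\Psi'=t^{m+1}\varpi+t^{i+1}\big(J(d_\N f)\one+\nabla_0Y\big)+O(t^{i+2}). \]
The class of $J(d_\N f)\one$ is non-zero. Hence $i=m$, and
\begin{equation}\label{change}
o(\Psi')=o(\Psi)+[J(d_\N f)\one].
\end{equation}
Conversely, $\Psi+t^mf\one$ is $m$-parallel for every $f\in C_0^\infty$. Thus $o(\Psi)$ modulo $\mathfrak X^-$ is independent of $\Psi$, and so invariant. By Lemma \ref{cohom}(ii), $o(\Psi)=[J(\beta)\one]$ for some one-form $\beta$ on $\N$.

\medskip\noindent\textbf{Step 2: The form $\beta$ is closed.}
Work on one fibre, and change $\Psi_{m+1}$ so that
\begin{equation}\label{step2}
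(\nabla-\alpha)\Psi=t^{m+1}J(\beta)\Psi+t^{m+2}\varpi'+O(t^{m+3}).
\end{equation}
Write $\beta=\sum_l h_l\,d_\N f_l$ as a finite sum. Since $tJ(d_\N f)=[\nabla,f]$ and $\nabla^2$ is scalar, we have $[\nabla,J(d_\N f)]=0$. Therefore
\[ [\nabla,J(\beta)]=t\sum_lJ(d_\N h_l)\wedge J(d_\N f_l). \]
Apply $\nabla-\alpha$ to \eqref{step2}. As $2m+2\geq m+3$, we find that
\[ \sum_lJ(d_\N h_l)\wedge J(d_\N f_l)\one+\nabla_0\varpi' \]
is a scalar form times $\one$. The $\ad E\boxtimes\ad E$ component of the sum over $l$ is $-(j\otimes j)(d_\N\beta)$, so this form is exact on $\Conf_2\Sigma$. By Lemma \ref{cohom}(iii), $d_\N\beta=c\,\omega$ on a dense set, and hence everywhere. The function $c$ is constant because $d_\N c\wedge\omega=0$, and it is zero because $\omega$ is not exact.

\medskip\noindent\textbf{Step 3: Conclusion.}
Since $\N$ is simply connected, $\beta$ is exact. By \eqref{change}, a change of $\Psi_m$ removes the obstruction. Each coefficient is changed at most twice, so the induction produces a solution. Step 1 shows that it is unique, and uniqueness implies invariance.
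\end{proof}

\subsection{Fusion of the marked points}

\begin{proposition}\label{formal}
There is a $\Gamma$-invariant series $z=1+\sum_{m\geq1}t^mz_m$, with $z_m\in C^\infty(\T\times\N)$, such that $dz=t\Phi z$. Every invariant formal solution is a multiple of $z$ by an element of $\bC[[t]]$.
\end{proposition}

\begin{proof}
Near the diagonal put $z_1-z_2=\varrho e^{i\vartheta}$ and use a $\nabla_0$-parallel frame. By (K3), up to a scalar form,
\[ \nabla=d+t\Lambda\,\frac{d\varrho}{\varrho}+tB . \]
Here $\Lambda$ is a constant multiple of $\Omega+\overline\Omega$, and the coefficients of $B$ are smooth in $(\varrho,\vartheta,z_2,\tau,E)$ up to $\varrho=0$. At $\varrho=0$, the component $B_\vartheta$ is a multiple of $\Omega-\overline\Omega$, and the components along the diagonal are those of the one-point connection for $V_1\otimes V_1^*$. All of these commute with $\Lambda$.

Multiply $\Psi$ by a scalar so that it is parallel in the $\varrho$-direction, and put $Y=\varrho^{t\Lambda}\Psi$. Then
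\[ \pa_\varrho Y=-t\varrho^{t\Lambda}B_\varrho\,\varrho^{-t\Lambda}Y . \]
By induction on the order in $t$, the right side is bounded at each order by a power of $|\log\varrho|$, and so are its derivatives in the other variables. Thus $Y$ converges, with these derivatives, as $\varrho\to0$. The limit is parallel up to a scalar form for the connection at $\varrho=0$.

Now project both $V_1\otimes V_1^*$ and its conjugate onto their trivial summands. This is the contraction $\tr:a\otimes b\mapsto\tr(ab)$, and $\Omega$ and $\overline\Omega$ act on the image by the same number. It follows that
\[ z'=\lim_{z_1\to z_2}\frac{\tr\Psi}{\int_\N\tr\Psi} \]
exists and is independent of $\vartheta$. Being canonical, it is $\Gamma$-invariant. By (K1) it is independent of $z_2$ and satisfies $(d-t\Phi)z'=\alpha'z'$, with $\alpha'=O(t)$ an invariant scalar form on $\T$. Flatness gives $d\alpha'=0$. As $H^1(\Gamma,\bC)=0$, we have $\alpha'=da$ for an invariant $a=O(t)$, and $z=e^{-a}z'$ is the required series.

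The lowest coefficient of any invariant formal solution is constant by \eqref{const}. Subtracting multiples of $z$ successively proves the last claim.
\end{proof}

\subsection{Growth of the coefficients}

Let $\N_r$ be the $r$-neighbourhood of $\N$ in a complexification, and let $\|\cdot\|_r$ be the supremum norm of holomorphic functions on $\N_r$. Because of Lemma \ref{expand}, solving the equations $f\circ\gamma-f=c_\gamma$ \emph{enlarges} the domain of analyticity.

\begin{lemma}\label{gain}
There is a finite set $S\subset\Gamma$ with the following property for all small $r>0$. If $f\in C_0^\infty$ and each $f\circ\gamma-f$, $\gamma\in S$, has a bounded holomorphic extension to $\N_r$, then $f$ extends to $\N_{2r}$ and
\[ \|f\|_{2r}\leq C_r\max_{\gamma\in S}\|f\circ\gamma-f\|_r . \]
\end{lemma}

The proof is given in Appendix A.

\begin{proposition}\label{gevrey}
Normalise $z$ by $\ell(z)=1$. For every compact $K\subset\T$ there is a constant $C$ with $\|z_m(\tau)\|_{C^2(\N)}\leq C^{m+1}m!$ for all $m$ and all $\tau\in K$.
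\end{proposition}

\begin{proof}
Series with such bounds are closed under division by scalar series $1+O(t)$ of the same kind. So we may instead assume that $f_m=z_m(\tau_0)$ has mean zero for $m\geq1$. Along a path from $\tau_0$ to $\tau$ we have
\begin{equation}\label{transport}
z_m(\tau)=f_m+\sum_{i=1}^mT_if_{m-i},
\end{equation}
where $T_i$ is the $i$-fold iterated integral of $\Phi$. For small $r$ the coefficients of $\Phi$ along the path are holomorphic and bounded on $\N_{2r}$. We apply Cauchy's estimate $i$ times, losing width $r/i$ each time, and integrate over a simplex. This gives
\[ \|T_if\|_r\leq\frac{C^i\,i^{2i}}{i!}\|f\|_{2r}\leq C_1^i\,i!\,\|f\|_{2r}. \]
Invariance means $z_m(\gamma^{-1}\tau_0)=f_m\circ\gamma$. Using \eqref{transport} for $\gamma\in S$, together with Lemma \ref{gain}, we find inductively that $b_m=\|f_m\|_{2r}$ is finite and that
\[ b_m\leq C_r\sum_{i=1}^mC_1^i\,i!\,b_{m-i}. \]
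Since $i!\,(m-i)!\leq m!$, the numbers $b_m/m!$ grow at most geometrically. A second use of \eqref{transport} gives the bound on $K$.
\end{proof}

\section{Borel summation and continuation in the level}

In this section we prove Theorem \ref{main}. We first work with one admissible average $\Av$, with domain $U$, and then let $U$ exhaust $M$.

\subsection{Preparations}

\paragraph{The energy identity.}
For smooth invariant functions on $\T\times\N$ put $(\psi,\chi)=\Av(\langle\psi,\chi\rangle\eta)$, where $\langle\cdot,\cdot\rangle$ is the product of $L^2(\N)$, linear in the first argument. Write $\|\psi\|$ for the associated norm. For one-forms with values in $L^2(\N)$, let $(\cdot,\cdot)$ be the average of the $L^2$ products of their restrictions to the curves $B_a$. Define hermitian forms
\[ \sP(\psi,\chi)=(d\psi,d\chi),\quad \sR(\psi,\chi)=(\Phi\psi,\Phi\chi),\quad \sW(\psi,\chi)=-(d\psi,\Phi\chi)-(\Phi\psi,d\chi). \]
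We abbreviate $\sP(\psi,\psi)$ to $\sP(\psi)$, and similarly for the other forms.

Let $x+iy$ be a coordinate on $B_a$. The operators $\Phi_x,\Phi_y$ are symmetric and $B_a$ has no boundary. By Stokes' theorem, $\sW(\psi,\chi)$ is the average of
\[ \int_{B_a}\big\langle(\pa_x\Phi_x+\pa_y\Phi_y)\psi,\chi\big\rangle\,dx\,dy . \]
Split $\sW=\sW_++\sW_0$ according to $\Phi=dA+\Theta$. The quadratic form of $A(\tau)$ is a positive multiple of $\int_\N|d_\N f|^2_\tau$, and the measure does not depend on $\tau$. So $\sW_+$ is obtained by integrating the Levi forms of Lemma \ref{convex}, applied to the real and imaginary parts of $d_\N\psi$. With Lemma \ref{average}(i) this gives, for compact $K\subset U$,
\begin{equation}\label{W}
\sW_+(\psi)\geq c_K\|d_\N\psi\|^2_{L^2(K\times\N)},\qquad|\sW_0(\psi)|\leq C\|\psi\|^2 .
\end{equation}
Put $D_\ka=\ka d-\Phi$. Expanding the product gives
\begin{equation}\label{energy}
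Q_\ka(\psi,\chi):=\ka^{-1}(D_\ka\psi,D_{\bar\ka}\chi)=\big(\ka\sP+\sW+\ka^{-1}\sR\big)(\psi,\chi).
\end{equation}
This form is holomorphic in $\ka$. For $\re\ka>0$, both $\ka$ and $\ka^{-1}$ have positive real part.

\paragraph{Function spaces.}
Let $\CD$ be the Hilbert space completion of the smooth invariant functions for $\|\psi\|_\CD^2=\sP(\psi)+\sR(\psi)+\|\psi\|^2$. All the forms above, the functional $\ell$ and the operator $D_\ka$ are bounded on $\CD$. By \eqref{W}, elements of $\CD$ are locally of class $H^1$ in all variables over $U$. Lemma \ref{average}(ii), applied to $u(\tau)=\|\psi(\tau)\|_{L^2(\N)}$, gives
\begin{equation}\label{conc}
\|\psi\|^2\leq\epsilon\,\sP(\psi)+C_\epsilon\|\psi\|^2_{L^2(K_\epsilon\times\N)},\qquad K_\epsilon\subset U\text{ compact}.
\end{equation}
By Rellich's theorem, bounded sets of $\CD$ are therefore precompact for $\|\cdot\|$. Let $\mathcal S(\ka)\subset\CD$ be the kernel of $D_\ka$.

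\begin{lemma}\label{fredholm}
For $\re\ka>0$ we have $\|\psi\|_\CD\leq C_\ka(\|D_\ka\psi\|+\|\psi\|)$. The operator $D_\ka$ has closed range and finite-dimensional kernel. The function $\dim\mathcal S(\ka)$ takes its minimum value outside a discrete subset of the half-plane.
\end{lemma}

\begin{proof}
By \eqref{W} and \eqref{energy},
\[ c_\ka\|\psi\|^2_\CD-C\|\psi\|^2\leq\re Q_\ka(\psi,\psi)\leq C_\ka\|D_\ka\psi\|\,\|\psi\|_\CD . \]
This gives the estimate, and compactness gives the second claim. For a linear family of semi-Fredholm operators, the nullity is upper semicontinuous and is constant on a punctured neighbourhood of each point \cite[IV.5.22, IV.5.31]{Ka}. The last claim follows because the half-plane is connected.
\end{proof}

\subsection{Exact solutions at large level}

\begin{proposition}\label{large}
There is $\ka_0>0$ such that for $\re\ka\geq\ka_0+1$ the space $\mathcal S(\ka)$ contains an element $\psi_\ka$ with $\ell(\psi_\ka)=1$ and
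\begin{equation}\label{approx}
\Big\|\psi_\ka-\sum_{j\leq m}z_j\ka^{-j}\Big\|_\CD\leq C^{m+1}m!\,|\ka|^{2-m}\qquad(m\geq0).
\end{equation}
Consequently $\mathcal S(\ka)\neq0$ whenever $\re\ka>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Coercivity.} We claim that, for some $\ka_0$,
\[ \ka_0\sP(\psi)+\sW(\psi)+\ka_0|\ell(\psi)|^2\geq\|\psi\|^2 . \]
Otherwise there are $\psi_i$ with $\|\psi_i\|=1$, $\sP(\psi_i)\to0$, $\ell(\psi_i)\to0$ and $\sW_+(\psi_i)$ bounded. By \eqref{W}, a subsequence converges in $L^2_{\rm loc}$ over $U$. The limit is constant by \eqref{const} and is killed by $\ell$, so it is zero. This contradicts \eqref{conc}.

For $\re\ka\geq\ka_0+1$, the form $\widetilde Q_\ka(\psi,\chi)=Q_\ka(\psi,\chi)+\ka_0\ell(\psi)\overline{\ell(\chi)}$ therefore satisfies
\begin{equation}\label{coercive}
\re\widetilde Q_\ka(\psi,\psi)\geq|\ka|^{-2}\|\psi\|^2_\CD .
\end{equation}
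By the Lax--Milgram theorem there is a unique $\psi_\ka\in\CD$ with $\widetilde Q_\ka(\psi_\ka,\chi)=\ka_0\overline{\ell(\chi)}$ for all $\chi$. It is holomorphic in $\ka$.

\medskip\noindent\textbf{Step 2: Comparison with the formal solution.}
The partial sum $z^{(m)}=\sum_{j\leq m}z_j\ka^{-j}$ satisfies $\ell(z^{(m)})=1$ and $D_\ka z^{(m)}=-\ka^{-m}\Phi z_m$. By \eqref{energy} and Proposition \ref{gevrey},
\[ |\widetilde Q_\ka(\psi_\ka-z^{(m)},\chi)|\leq C^{m+1}m!\,|\ka|^{-m}\|\chi\|_\CD . \]
Together with \eqref{coercive} this proves \eqref{approx}.

\medskip\noindent\textbf{Step 3: The error vanishes.}
We deduce, with a larger $C$, that
\[ \|D_\ka\psi_\ka\|+|\ell(\psi_\ka)-1|\leq C^{m+1}m!\,|\ka|^{3-m} \]
for all $m$. Taking $m=\lfloor|\ka|/2C\rfloor$ bounds the left side by $C'e^{-c|\ka|}$, with $c>0$, on the whole half-plane $\re\ka\geq\ka_0+1$. A holomorphic function with such a bound is zero. Indeed, a non-zero bounded holomorphic function $f$ on a half-plane has $\int(1+s^2)^{-1}\log|f(a+is)|\,ds>-\infty$ on vertical lines. Hence $D_\ka\psi_\ka=0$ and $\ell(\psi_\ka)=1$.

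Thus $\mathcal S(\ka)\neq0$ on an open set, and the last claim follows from Lemma \ref{fredholm}.
\end{proof}

\subsection{Global solutions and unitary levels}

Put $\sigma=\re(1/\ka)$. For $\psi\in\mathcal S(\ka)$ we have $\sP(\psi)=|\ka|^{-2}\sR(\psi)$. The real part of \eqref{energy} then gives
\begin{equation}\label{uniform}
2\sigma\sR(\psi)+\sW_+(\psi)\leq C\|\psi\|^2 ,
\end{equation}
with $C$ \emph{independent of $\ka$}. This uniformity will carry the solutions to the imaginary axis.

\begin{lemma}\label{unique}
If $\re\ka>0$ and $\psi\in\mathcal S(\ka)$ vanishes on $O\times\N$, then $\psi=0$.
\end{lemma}

\begin{proof}
Let $x_i$ be the real and imaginary parts of holomorphic coordinates on a ball in $U$, and put $w=\langle\psi,\psi\rangle$. The functions $\psi$, $d\psi$, $\Phi\psi$ and $d_\N\psi$ are simultaneous $L^2_{\rm loc}$-limits of smooth ones, so the Leibniz rule applies. It gives $\pa_iw=2\sigma\langle\Phi_i\psi,\psi\rangle$ and
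\[ \sum_i\pa_i^2w=4\sigma^2\sum_i\langle\Phi_i\psi,\Phi_i\psi\rangle+2\sigma\sum_i\langle(\pa_i\Phi_i)\psi,\psi\rangle\geq\frac{|dw|^2}{w}-Cw . \]
The inequality uses Cauchy--Schwarz and Lemma \ref{convex}. It survives mollification, because $|p|^2/w$ is convex in $(p,w)$. So $\log(w+\delta)+C|x|^2$ is subharmonic for all $\delta>0$. Letting $\delta\to0$, we see that on the ball $w$ is either zero almost everywhere or positive almost everywhere.

Since $U$ is connected, $\psi$ vanishes over $U$. Then \eqref{conc} gives $\|\psi\|=0$, and Lemma \ref{fredholm} gives $\psi=0$.
\end{proof}

\begin{lemma}\label{limit}
Let $\re\ka_i>0$ and $1/\ka_i\to t_\infty\in i\mathbb R$. Let $\psi_i\in\mathcal S(\ka_i)$ have norm one in $L^2(O\times\N)$. Then a subsequence converges over $U$, strongly in $L^2_{\rm loc}$ and weakly in $L^2_{\rm loc}(H^1(\N))$. The limit solves $d\psi=t_\infty\Phi\psi$, and $\|\psi(\tau)\|_{L^2(\N)}$ is constant.
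\end{lemma}

\begin{proof}
First normalise instead by $\|\psi_i\|=1$. By \eqref{uniform} and \eqref{W}, the sequence is bounded in $L^2_{\rm loc}(H^1(\N))$. So $d\psi_i=\ka_i^{-1}\Phi\psi_i$ is bounded in $L^2_{\rm loc}(H^{-1}(\N))$. These two bounds imply precompactness in $L^2_{\rm loc}$, by the Aubin--Lions lemma. Any limit solves the limiting equation.

We must exclude loss of mass. For smooth $\psi$ the form $\langle\Phi\psi,\psi\rangle$ is real, so $u=\|\psi(\tau)\|_{L^2(\N)}$ satisfies
\[ |du|\leq\sigma|\Phi\psi|+|\ka|^{-1}|D_\ka\psi| \]
in every tangent direction. By approximation and \eqref{uniform}, the averaged Dirichlet integral of $u_i$ is at most $\sigma_i^2\sR(\psi_i)\leq C\sigma_i$, which tends to zero. Lemma \ref{average}(i) shows that the limit of $u_i$ is constant on $U$, and Lemma \ref{average}(ii) shows that the constant is not zero. The two normalisations therefore differ by factors with a positive limit.
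\end{proof}

\paragraph{Proof of Theorem \ref{main}.}
Take admissible averages $\Av_1\leq\Av_2\leq\cdots$ whose domains exhaust $M$, with spaces $\CD_j$ and $\mathcal S_j(\ka)$. Suppose first that $\re\ka>0$. We claim that
\begin{equation}\label{invlim}
\Sol(\ka)=\varprojlim\mathcal S_j(\ka).
\end{equation}
A compatible sequence clearly defines an element of $\Sol(\ka)$. Conversely, let $\psi\in\Sol(\ka)$. Mollify it in product charts, using an invariant partition of unity, to get smooth invariant functions $\psi^\epsilon$. The second-order terms of $D_\ka$ involve only derivatives along $\N$, and $d_\N\psi\in L^2_{\rm loc}$. Friedrichs' commutator lemma therefore gives $\psi^\epsilon\to\psi$ and $D_\ka\psi^\epsilon\to0$ in $L^2_{\rm loc}$. By Lemmas \ref{average}(i) and \ref{fredholm}, $\psi^\epsilon$ converges in each $\CD_j$. This proves \eqref{invlim}.

The spaces $\mathcal S_j(\ka)$ are finite-dimensional, and they are non-zero by Proposition \ref{large}. The maps between them are injective by Lemma \ref{unique}, so they are eventually isomorphisms. Thus $0\neq\Sol(\ka)\subset\mathcal S_1(\ka)$, which proves (i) for $\re\ka>0$.

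Next, $\ell$ is injective on $\mathcal S_1(\ka)$ when $\re\ka>0$ and $|\ka|$ is large. Otherwise Lemma \ref{limit} with $t_\infty=0$, together with \eqref{const}, would give a non-zero constant killed by $\ell$. For such $\ka$, all the spaces $\mathcal S_j(\ka)$ thus have dimension one. Lemma \ref{fredholm}, applied to $\mathcal S_1$, now gives (ii).

For the same $\ka$, the operator $(D_\ka,\ell)$ on $\CD_j$ is injective with closed range. Locally it has a left inverse holomorphic in $\ka$, so $Z_\ka$ is holomorphic. Given $K$, choose $j$ so that the domain of $\Av_j$ contains its image. For large $\re\ka$, the element $Z_\ka$ coincides with the element $\psi_\ka$ of Proposition \ref{large}. Estimate \eqref{approx} with $m+2$ in place of $m$, together with Proposition \ref{gevrey}, gives the bound in (iii). The statement on formal solutions is Proposition \ref{formal}.

Finally let $\ka\neq0$ be imaginary. Choose $\ka_i\to\ka$ with $\re\ka_i>0$, and $\psi_i\in\Sol(\ka_i)$ of norm one in $L^2(O\times\N)$. Apply Lemma \ref{limit} to each $\Av_j$ and take a diagonal subsequence. The limit belongs to $\Sol(\ka)$, and its $L^2(\N)$-norm is a non-zero constant. This completes the proof of (i). \qed

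\subsection{The scalar product of conformal blocks}

For a positive multiple $k$ of $n$, the spaces $H^0(\N,\CL^k)$ carry Hitchin's projectively flat connection. It is known to be projectively unitary, through its comparison with topological field theory \cite{La,AU}. Gaw\k{e}dzki \cite{Ga} argued that the invariant scalar product is given by integration against the $SL(n,\bC)/SU(n)$ partition function. Our solution has this property.

\begin{corollary}\label{blocks}
For all sufficiently large multiples $k$ of $n$, the formula $\int_\N Z_{k+n}\,\theta\,\overline{\theta'}$ defines a positive definite hermitian form on $H^0(\N,\CL^k)$ which is projectively parallel. Here $\theta\overline{\theta'}$ is written in the frame of Section 2.3.
\end{corollary}

\begin{proof}
Put $\ka=k+n$. The function $Z_\ka$ is real by uniqueness. On the products $\theta\overline{\theta'}$, Hitchin's connection acts as $d+\ka^{-1}\Phi$ up to a scalar form. Since $\Phi$ is symmetric and $dZ_\ka=\ka^{-1}\Phi Z_\ka$, the pairing is projectively parallel.

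It suffices to check positivity at one point. Fix $m>\dim_\bC\N$. By Theorem \ref{main}(iii), on a subset of $O$ of positive measure, $Z_\ka(\tau)$ is the sum of a function which is uniformly $1+O(1/k)$ and an error of $L^2(\N)$-norm $O(k^{-m})$. The standard bound $\|\theta\|^2_{L^\infty}\leq Ck^{\dim_\bC\N}\|\theta\|^2_{L^2}$ shows that the error contributes $o(\|\theta\|^2_{L^2})$.
\end{proof}

\appendix
\section{Gain of analyticity}

We prove Lemma \ref{gain}. Let $p=\dim_{\mathbb R}\N$. Cover $\N$ by finitely many coordinate balls $V$, each relatively compact in an analytic chart, and put
\[ a_m(f)=\max_{V,\,|\alpha|=m}\frac{\|\pa^\alpha f\|_{L^2(V)}}{\alpha!},\qquad |f|_{r,m}=\max_{i\leq m}a_i(f)r^i,\qquad |f|_r=\sup_m|f|_{r,m}. \]
By the inequalities of Sobolev and Cauchy, the norms $|\cdot|_r$ and $\|\cdot\|_r$ control each other after $r$ is multiplied by a factor depending only on the charts. It is therefore enough to show that for each $\lambda>1$ there is a finite set $S$ such that, for all small $r$,
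\begin{equation}\label{goal}
|f|_{\lambda r}\leq C\,c(f),\qquad c(f)=\max_{\gamma\in S}|f\circ\gamma-f|_r .
\end{equation}
Below, $C_0$ depends only on the charts and on the metric at $\tau_0$. The constants $C$ may also depend on $S$ and $r$, but not on $f$ or $m$. Take a finite symmetric generating set $S$ as in Lemma \ref{expand}, with $L=4p^2C_0^2\lambda$.

\medskip\noindent\textbf{Step 1: Contracted directions.}
Fix $x\in\overline V$. By Lemma \ref{expand}, the convex hull of
\[ \bigcup_{\gamma\in S}\{y\in T_x\N:|d\gamma(y)|\leq1\} \]
contains the ball of radius $L$. Choose $y_1,\dots,y_p$ in this union with $|\det(y_1,\dots,y_p)|$ maximal, and let $\gamma_1,\dots,\gamma_p$ be corresponding elements of $S$. By Cramer's rule, each point of the convex hull has coefficients of size at most one in this basis. So each coordinate vector is a combination of the $y_l$ with coefficients of size at most $C_0/L$.

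Regard the $y_l$ as constant vector fields. Choose a neighbourhood $V'$ of $x$ so small that each $\gamma_l$ maps it into one of the balls, and that $d\gamma_l(y_l)$ has coordinates at most $C_0$ on a complex neighbourhood of $\overline{V'}$.

\medskip\noindent\textbf{Step 2: Derivatives along $y_l$.}
Let $r$ be small and $x'\in V'$. The disc $s\mapsto\gamma_l(x'+sy_l)$, $|s|\leq r/2C_0$, stays in the polydisc of radius $r/2$ about $\gamma_lx'$. Write $f=h\circ\gamma_l$ with $h=f\circ\gamma_l^{-1}$, so that
\[ |h|_{r,m}\leq B_m:=|f|_{r,m}+c(f). \]
To compute derivatives of order $i\leq m$ at $x'$, we may replace $h$ by its Taylor polynomial of degree $m$ at $\gamma_lx'$. Cauchy's estimate gives
\[ \frac{|\pa_{y_l}^if(x')|}{i!}\leq\Big(\frac{2C_0}{r}\Big)^i\sum_{|\alpha|\leq m}\frac{|\pa^\alpha h(\gamma_lx')|}{\alpha!}\Big(\frac r2\Big)^{|\alpha|}. \]
Taking $L^2$ norms, we get $\|\pa^i_{y_l}f\|_{L^2(V')}\leq C\,i!\,(2C_0/r)^iB_m$.

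\medskip\noindent\textbf{Step 3: Mixed derivatives.}
Let $V''\Subset V'$ be a neighbourhood of $x$. There are cut-off functions $\chi_m$, supported in $V'$ and equal to one on $V''$, with $|\pa_{y_l}^i\chi_m|\leq(C_1m)^i$ for $i\leq m$ \cite[Theorem 1.4.2]{Ho}. The constant $C_1$ does not depend on $m$ or $r$. For small $r$, the Leibniz rule gives
\[ \|\pa^m_{y_l}(\chi_mf)\|_{L^2}\leq C\,m!\Big(\frac{2C_0}{r}\Big)^me^{C_1mr/2C_0}B_m\leq C\,m!\Big(\frac{4C_0}{r}\Big)^mB_m . \]
By Step 1, $|\xi^\alpha|\leq(pC_0/L)^m\max_l|\xi(y_l)|^m$ for $|\alpha|=m$ and every covector $\xi$. We apply Plancherel's theorem and use $m!\leq p^m\alpha!$. Covering each $\overline V$ by finitely many sets $V''$, we obtain
\begin{equation}\label{boot}
a_m(f)\leq C\Big(\frac{4p^2C_0^2}{Lr}\Big)^mB_m=C(\lambda r)^{-m}\big(|f|_{r,m}+c(f)\big).
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
Choose $m_0$ with $C\lambda^{-m_0}\leq1/2$. Each $|f|_{r,m}$ is finite because $f$ is smooth, so \eqref{boot} yields $|f|_{r,m}\leq|f|_{r,m_0}+c(f)$ for all $m$. Inserting this into \eqref{boot} gives
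\[ |f|_{\lambda r}\leq C\big(\|f\|_{H^{m_0}(\N)}+c(f)\big). \]
If \eqref{goal} failed, there would be $f_i\in C_0^\infty$ with $|f_i|_{\lambda r}=1$ and $c(f_i)\to0$. A subsequence would converge in $H^{m_0}$ to a $\Gamma$-invariant function of mean zero, which vanishes by ergodicity. This contradicts the last inequality. \qed

\end{document}
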